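# The decision depth of sampling a Hamming slice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many random bits each output of a sampler must read to generate a uniformly random string of length $n$ with exactly $k$ ones. The number of input bits is unrestricted, and the outputs may read them adaptively. Order $\log n$ reads are known to suffice. We show that they are necessary for every $1\le k\le n-1$: with at most $(\log_2 n)/100$ reads per output, the total variation distance from the target is $1-O(n^{-1/100})$. For $k=\lfloor n/2\rfloor$, where earlier lower bounds grew like an iterated logarithm, $d$ reads leave a distance of at least $1-2^{O(d)}/\sqrt n$, and the power of $n$ is optimal. Logarithmic lower bounds also hold for majority and for weights restricted modulo an odd number. The argument treats the sampler as a randomized experiment with unknown interference.

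## 1 Introduction

Generating a distribution can be much easier than recognizing its support. To decide whether a string has an even number of ones, one must read all of it. To generate a random such string, it is enough to place $n$ fair bits on a circle and output the sums of neighboring bits modulo two. Viola (2012a) asked whether a similar shortcut exists for strings with exactly $n/2$ ones. Samplers that read $O(\log n)$ bits per output are known. For constant error, the best lower bounds grow like an iterated logarithm.

We close this gap. The obstacle is that a sampler may share its inputs among its outputs in any pattern it likes. Sävje, Aronow and Hudgens (2021) met the same obstacle in causal inference, where one unit's treatment may affect other units' outcomes in unknown ways. Their idea is to leave the pattern unidentified. Once the effect of incidental treatments is marginalized out, an average of outcomes concentrates whenever few pairs of units are affected by a common treatment. We apply this idea to samplers, with input bits as treatments and output bits as outcomes.

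There are four contributions. The first concerns dense slices. We fix the few inputs that reach many outputs and marginalize over the rest. If many outputs are then biased or correlated, an average of pairwise products exposes the sampler. If not, the number of ones cannot concentrate on a single value.

The second is a bound for sparse slices that removes a doubly logarithmic factor from the best earlier result. Together with the first, it shows that the depth needed for every nontrivial slice is $\Theta(\log n)$.

The third concerns data structures. We determine, to leading order, the redundancy needed to store a set containing half of the universe when membership queries make few adaptive probes.

The fourth extends the logarithmic lower bound to weights restricted modulo an odd number and to strings with a majority of ones.

## 2 Related work

Viola (2012a) proved two lower bounds for the middle slice. Nonadaptive samplers need $\Omega(\log n)$ reads if the number of inputs exceeds the entropy of the target by at most $n^{1-\Omega(1)}$. Without that restriction, depth $d$ leaves a distance of at least $2^{-O(d)}-O(1/n)$, which gives no growing lower bound at constant error. Proportions such as $k/n=1/3$ are easier, because a shallow tree cannot match even one marginal probability (Viola, 2012b).

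Filmus, Leigh, Riazanov and Sokolov (2023) showed that adaptive samplers need depth $\Omega(\log(n/k)/\log\log(n/k))$ when $k=o(n)$. They also record the upper bound, which follows from Viola (2012a) and Czumaj (2015): every slice can be sampled in depth $O(\log n)$ with inverse polynomial error.

The closest results are due to Kane, Ostuni and Wu (2024). They proved superconstant lower bounds for slices and modular constraints with no restriction on the number of inputs. For the middle slice, their bound is of iterated logarithm order. Kane, Ostuni and Wu (2025) then classified the uniform symmetric distributions that can be sampled with constant locality, which rules out majority at constant depth. We know of no stronger bounds for these problems, although we cannot exclude very recent independent work.

Several of our ingredients come from this literature. Viola fixes inputs of high degree, uses the fact that shallow trees have dyadic probabilities, and applies the Littlewood–Offord inequality. Kane, Ostuni and Wu split the conditional samplers into those that are far from a product distribution and those whose weight is dispersed. Our bound for sparse slices rests on an argument of Lovett, Wu and Zhang (2021), which we reproduce.

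What is new is that means and pairwise covariances suffice to make the split. The resulting test has a strength that does not depend on how much interference remains after conditioning. The interference enters only through the variance bound of Sävje, Aronow and Hudgens, where its cost is polynomial.

## 3 Samplers as experiments

Let $Z=(Z_1,\dots,Z_m)$ be independent fair bits, where $m$ is arbitrary.

**Definition 1 (Forest).** A *forest of depth* $d\ge1$ is a list of functions $y_1,\dots,y_n\colon\{0,1\}^m\to\{0,1\}$, each computed by a decision tree that reads at most $d$ inputs on every path. Its output is $Y=(y_1(Z),\dots,y_n(Z))$, and its weight is $S=Y_1+\dots+Y_n$.

A sampler in which each output depends on $d$ fixed inputs is a special case. Our lower bounds therefore apply to locality as well.

Let $U_k$ be the uniform distribution on the strings in $\{0,1\}^n$ with $k$ ones, called the $k$th *slice*. Let $B_p$ be the distribution of $n$ independent bits with mean $p$.

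**Definition 2 (Overlap).** The overlap of $Y$ with a distribution $\nu$ is
$$
\operatorname{ov}(Y,\nu)=\sum_{y\in\{0,1\}^n}\min\{\Pr(Y=y),\nu(y)\}.
$$

The total variation distance is one minus the overlap. For every set $F$ of strings,
$$
\operatorname{ov}(Y,\nu)\le\Pr(Y\notin F)+\nu(F). \tag{1}
$$
Throughout, $C$ and $c$ denote positive absolute constants whose values may change.

## 4 Quantifying interference

The following lemma restates, for our setting, the variance bound that Sävje, Aronow and Hudgens (2021) use for Bernoulli experiments, together with their Lemma 1. All proofs are in Supplement A.

**Lemma 1.** *Let $g_1,\dots,g_a$ be functions of $Z$, each with values in an interval of length one. Suppose that $g_i$ depends only on the inputs in a set $W_i$, and let $c_\ell$ be the number of these sets that contain input $\ell$. Then*
$$
\operatorname{Var}\Big(\sum_i g_i\Big)\le\frac14\,\#\{(i,j):W_i\cap W_j\ne\emptyset\}\le\frac14\sum_\ell c_\ell^2\le\frac14\Big(\max_\ell c_\ell\Big)\sum_i|W_i|.
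$$

The number of pairs, divided by $a$, plays the role of their average interference dependence. No other information about the sets is needed.

### 4.1 Restricting interference

We cannot assume that a sampler has little interference, since one input may reach every output. We enforce the restriction by conditioning.

Fix a reference probability $p\in(0,1/2]$ and put
$$
w=2^d,\qquad \delta=\min\Big\{p,\frac1{2w^2}\Big\},\qquad \lambda=\frac w\delta,\qquad D=\frac{16w}{\delta^2}.
$$
Note that $wD=16\lambda^2$. Let $V_i$ be the set of inputs that appear anywhere in tree $i$, so that $|V_i|<w$. Call an input a *hub* if it appears in more than $D$ trees. The set $H$ of hubs satisfies
$$
|H|\le nw/D=n\delta^2/16. \tag{2}
$$
For $\rho\in\{0,1\}^H$, a subscript $\rho$ denotes conditioning on $Z_H=\rho$. The conditional sampler is again a forest of depth $d$, and each of its inputs appears in at most $D$ trees.

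### 4.2 Regular and irregular assignments

**Definition 3 (Regularity).** Output $i$ is *regular* under $\rho$ if
$$
|\mathrm E_\rho[Y_i]-p|<\delta\qquad\text{and}\qquad \operatorname{Cov}_\rho(Y_i,Y_j)=0\quad\text{for all }j\ne i.
$$
The assignment $\rho$ is *regular* if at least $n/2$ outputs are regular under it.

The definition asks for covariances that are exactly zero. This is reasonable because every covariance is a multiple of $w^{-2}$, so one that is not zero is large enough to detect.

**Lemma 2.** *There is a set $E\subseteq\{0,1\}^n$ such that*
$$
B_p(E)\le\exp\Big(-\frac{n}{16\lambda^2}\Big)
\qquad\text{and}\qquad
\Pr(Z_H\text{ is irregular},\ Y\notin E)\le\frac{2^{12}\lambda^6}{n}.
$$

The two bounds play different roles. The set $E$ is a union of tests, one for each irregular assignment, so each test must have exponentially small probability under $B_p$. The sampler, however, only has to trigger the test that belongs to its own assignment. Lemma 1 is enough for that.

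Under a regular assignment, many inputs move the weight. Congruence modulo zero means equality in what follows.

**Lemma 3.** *Let $\rho$ be regular. Suppose that $q=0$, or that $p=1/2$ and $q\ge3$ is odd. There is a set $J$ of inputs outside $H$ such that, given $Z_H=\rho$,*
$$
S=S_0+\sum_{\ell\in J}\Delta_\ell Z_\ell ,
$$
*where $S_0$ and the $\Delta_\ell$ are integer-valued functions of the inputs outside $J$. The number $N$ of indices $\ell\in J$ with $\Delta_\ell\not\equiv0\pmod q$ satisfies*
$$
\Pr{}_\rho\Big(N<\frac{n}{2^9\lambda^4}\Big)\le\frac{2^{15}\lambda^9}{n}.
$$

## 5 Lower bounds for slices

### 5.1 Dense slices

Lemmas 2 and 3 show that a sampler either lands in a set that the slice almost never visits, or is unlikely to have the right weight.

**Proposition 1.** *For $1\le k\le n/2$, every forest of depth $d$ satisfies*
$$
\operatorname{ov}(Y,U_k)\le\frac{C\max\{8^d,\,2^dn/k\}^5}{\sqrt n}.
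$$
*In particular, $\operatorname{ov}(Y,U_{\lfloor n/2\rfloor})\le C\,2^{15d}/\sqrt n$.*

Independent fair bits have overlap of order $n^{-1/2}$ with the middle slice. The power of $n$ therefore cannot be improved.

### 5.2 Sparse slices

A sparse slice has too little entropy to absorb a union over the hub assignments. A different statistic exposes the sampler in this case, namely the position of its first one.

**Proposition 2.** *For $1\le k\le n$, every forest of depth $d$ satisfies*
$$
\operatorname{ov}(Y,U_k)\le3^d(k/n)^{1/3}.
$$

### 5.3 Arbitrary slices

The two ranges cover all slices. This gives the main result.

**Proposition 3.** *For every $1\le k\le n-1$, every forest of depth $d\le(\log_2n)/100$ satisfies*
$$
\operatorname{ov}(Y,U_k)\le Cn^{-1/100}.
$$

Combining this with the upper bound cited in Section 2 determines the depth.

**Corollary 1.** *Fix $\varepsilon\in(0,1)$. The smallest depth of a forest whose output is within total variation distance $\varepsilon$ of $U_k$ is $\Theta(\log n)$, uniformly over $1\le k\le n-1$.*

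Viola (2012a) observed that sampling bounds imply bounds for data structures. His reduction gives the following.

**Corollary 2.** *Suppose that every subset of $\{1,\dots,n\}$ of size $\lfloor n/2\rfloor$ is stored in $\log_2\binom n{\lfloor n/2\rfloor}+r$ bits, and that membership queries are answered with $d$ adaptive bit probes. Then*
$$
r\ge\tfrac12\log_2n-15d-C.
$$

Storing the indicator vector needs one probe and has $r=\frac12\log_2n+O(1)$. Hence $o(\log n)$ probes cannot improve on it to leading order.

## 6 Other symmetric distributions

The same split applies to targets that allow many weights.

**Proposition 4.** *Let $3\le q\le n^{1/3}$ be odd, and let $\Lambda$ be a nonempty set of residues modulo $q$. Let $\nu$ be uniform on the strings whose weight modulo $q$ lies in $\Lambda$. Every forest of depth $d\le(\log_2n)/100$ satisfies*
$$
\operatorname{ov}(Y,\nu)\le|\Lambda|/q+Cn^{-1/3}.
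$$

Independent fair bits achieve overlap $|\Lambda|/q+o(1)$. At this depth, a sampler thus gains essentially nothing over ignoring the constraint. The example in the introduction shows that the statement fails for $q=2$.

**Proposition 5.** *Let $\nu$ be uniform on the strings with at least $n/2$ ones. For sufficiently large $n$, the output of every forest of depth $d\le(\log_2n)/100$ is at total variation distance at least $1/8$ from $\nu$.*

Both results have the right order in the depth. Any symmetric distribution can be approximated in depth $O(\log n)$ by drawing the weight with $O(\log n)$ inputs and then sampling the corresponding slice.

## 7 Concluding remarks

A sampler can hide a parity constraint in correlations of very high order. It cannot hide a constraint on the exact weight in this way, because that constraint forces correlations between pairs. A shallow forest cannot make those correlations small, and counting shared inputs is enough to turn them into a test.

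Some questions remain. We have not optimized the constant $1/100$. The proof of Lemma 3 uses that an odd modulus does not divide a power of two, so it says nothing about weights restricted modulo four. Finally, the matching upper bound uses adaptive reads. Nonadaptive samplers obey our lower bounds but may need more.

---

# Supplement A: Proofs

## A1 Overview

Lemma 1 is applied twice, to the test statistic in Lemma 2 and to the count $N$ in Lemma 3. Propositions 1 and 4 combine those two lemmas. Proposition 5 combines Lemma 2 with a normal approximation. Proposition 2 is proved separately.

## A2 Miscellaneous lemmas

We use four published results.

**(F1)** If $g_1,\dots,g_a$ are martingale differences, each lying in an interval of length one given the past, then $\Pr(\sum_i g_i\ge t)\le\exp(-2t^2/a)$ for $t>0$ (Hoeffding, 1963).

**(F2)** If $N\ge1$ of the fixed numbers $\Delta_\ell$ are nonzero, then $\Pr(\sum_\ell\Delta_\ell Z_\ell=s)\le N^{-1/2}$ for every $s$ (Erdős, 1945).

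**(F3)** Let $x$ be uniform on $\{0,1\}^m$, and obtain $x'$ by resampling each coordinate independently with probability $1/2$. Then $\Pr(x\in A,\,x'\in A)\le\Pr(x\in A)^{4/3}$ for every set $A$. This is the small-set expansion theorem (O'Donnell, 2014, Chapter 9).

**(F4)** Suppose that $n$ variables bounded by one have a dependency graph of degree at most $L$, where $L\ge1$, and that their sum has variance $\sigma^2>0$. The distribution function of the sum differs from the normal one with the same mean and variance by at most $C(nL^2/\sigma^3)^{1/2}$ (Baldi and Rinott, 1989).

We also need two standard facts.

**Lemma A1.** *Every $\mathrm E_\rho[Y_i]$ is an integer multiple of $w^{-1}$, and every $\operatorname{Cov}_\rho(Y_i,Y_j)$ is an integer multiple of $w^{-2}$.*

*Proof.* A leaf at depth $t$ is reached with probability $2^{-t}$. The variable $Y_i$ is computed by a tree of depth at most $d$, and $Y_iY_j$ by a tree of depth at most $2d$. ∎

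**Lemma A2.** *Let $q=0$ or $q\ge2$. Let $f$ be a multilinear polynomial with integer coefficients and degree at most $t$. If $f\not\equiv0\pmod q$ at some point of the cube, then this holds with probability at least $2^{-t}$ at a uniform point.*

*Proof.* Choose a monomial of largest degree among those whose coefficient is nonzero modulo $q$. Fix all other variables arbitrarily. The coefficient is unchanged modulo $q$, and it is an alternating sum of the at most $2^t$ values of $f$ on the remaining subcube. One of these values is therefore nonzero modulo $q$. ∎

## A3 Proof of Lemma 1

If $W_i$ and $W_j$ are disjoint, then $g_i$ and $g_j$ are independent. Otherwise their covariance is at most $1/4$, because each has variance at most $1/4$. Input $\ell$ lies in $W_i\cap W_j$ for exactly $c_\ell^2$ ordered pairs, which gives the second inequality. The third follows from $\sum_\ell c_\ell=\sum_i|W_i|$. ∎

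## A4 Proof of Lemma 2

Fix an irregular $\rho$, and write $\mu_i=\mathrm E_\rho[Y_i]$.

*Constructing the test.* To each irregular output $i$ we attach a function $g_i$ on $\{0,1\}^n$ with $\mathrm E_\rho[g_i(Y)]\ge\delta$.

If $|\mu_i-p|\ge\delta$, let $g_i(y)=\pm(y_i-p)$, with the sign that makes the expectation positive.

Otherwise, there is an index $\pi(i)\ne i$ with $\operatorname{Cov}_\rho(Y_i,Y_{\pi(i)})\ne0$. By Lemma A1,
$$
\big|\mathrm E_\rho[(Y_i-p)(Y_{\pi(i)}-p)]\big|
=\big|\operatorname{Cov}_\rho(Y_i,Y_{\pi(i)})+(\mu_i-p)(\mu_{\pi(i)}-p)\big|
\ge w^{-2}-\delta\ge\delta .
$$
Let $g_i(y)=\pm(y_i-p)(y_{\pi(i)}-p)$, again with the sign that makes the expectation positive. In both cases, $g_i$ takes values in an interval of length one.

The cycles of the partial map $\pi$ are disjoint and have length at least two. Remove one index from each cycle, and let $A$ be the set of irregular outputs that remain. More than $n/2$ outputs are irregular, so $a=|A|\ge n/4$. Define
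$$
E_\rho=\Big\{y:\sum_{i\in A}g_i(y)\ge a\delta/2\Big\}.
$$

*The test under $B_p$.* Since $A$ contains no cycle, it can be ordered so that $\pi(i)$ precedes $i$ whenever both are in $A$. Reveal the coordinates outside $A$ first, and then those in $A$ in this order. Each $g_i$ equals $y_i-p$ times a factor that is already known and has absolute value at most one. By (F1),
$$
B_p(E_\rho)\le\exp(-a\delta^2/2)\le\exp(-n\delta^2/8).
$$
Let $E$ be the union of the sets $E_\rho$ over all irregular $\rho$. By (2),
$$
B_p(E)\le2^{n\delta^2/16}\exp(-n\delta^2/8)\le\exp(-n\delta^2/16).
$$
Since $\delta\ge1/\lambda$, this is the first claim.

*The test under the sampler.* Given $Z_H=\rho$, the variable $g_i(Y)$ depends on at most $2w$ inputs. These are the inputs outside $H$ that lie in $V_i$ or, when $\pi(i)$ is defined, in $V_{\pi(i)}$.

If $\pi(i)=j$, then trees $i$ and $j$ share an input outside $H$, because their outputs are correlated. Each $j$ therefore has at most $wD$ preimages under $\pi$. It follows that an input outside $H$ is used by at most $D+D\cdot wD\le2wD^2$ of the variables $g_i(Y)$. Lemma 1 gives
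$$
\operatorname{Var}_\rho\Big(\sum_{i\in A}g_i(Y)\Big)\le\tfrac14\cdot2wD^2\cdot2wa=(wD)^2a.
$$
The sum has mean at least $a\delta$. By Chebyshev's inequality,
$$
\Pr{}_\rho(Y\notin E)\le\Pr{}_\rho(Y\notin E_\rho)\le\frac{4(wD)^2}{a\delta^2}\le\frac{2^{12}\lambda^4}{n\delta^2}\le\frac{2^{12}\lambda^6}{n}.
$$
Averaging over the irregular assignments proves the second claim. ∎

## A5 Proof of Lemma 3

Condition on $Z_H=\rho$ throughout. For $\ell\notin H$, let $\Delta_\ell$ be the change in $S$ when $Z_\ell$ is changed from zero to one. Call $\ell$ *active* if $\Delta_\ell\not\equiv0\pmod q$ for some values of the other inputs.

*Every regular tree contains an active input.* Let $i$ be regular, and suppose that $V_i\setminus H$ contains no active input. Let $S'$ be the weight obtained when all inputs in $V_i\setminus H$ are set to zero. Changing them one at a time shows that $S-S'=qM$ for an integer-valued function $M$ of the inputs.

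The variable $S'$ is independent of $Y_i$. Regularity therefore gives
$$
\operatorname{Var}_\rho(Y_i)=\operatorname{Cov}_\rho(Y_i,S)=q\operatorname{Cov}_\rho(Y_i,M). \tag{3}
$$
Suppose that $q=0$. Then (3) says that $Y_i$ is constant. This is impossible, since $|\mathrm E_\rho[Y_i]-p|<\delta\le p\le1/2$.

Suppose instead that $p=1/2$ and $q\ge3$ is odd. Since $\delta<1/w$, Lemma A1 forces $\mathrm E_\rho[Y_i]=1/2$, so the left side of (3) is $1/4$. The covariance on the right is a dyadic rational, because $Y_i$ and $M$ are integer-valued functions of finitely many fair bits. Thus $q$ divides a power of two, which is also impossible.

*Choosing $J$.* At least $n/2$ trees are regular, and each input outside $H$ appears in at most $D$ trees. There are consequently at least $n/(2D)$ active inputs. Each shares a tree with at most $wD$ inputs, itself included. A greedy choice yields a set $J$ of active inputs, no two in the same tree, with
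$$
|J|\ge\frac n{2wD^2}.
$$
Each output involves at most one input in $J$. Hence $S=S_0+\sum_{\ell\in J}\Delta_\ell Z_\ell$, where $S_0$ and the $\Delta_\ell$ do not depend on the inputs in $J$.

*Bounding $N$.* A tree of depth $d$ computes a multilinear polynomial with integer coefficients and degree at most $d$. Each $\Delta_\ell$ is then such a polynomial of degree at most $d-1$. Lemma A2 gives $\mathrm E_\rho[N]\ge2|J|/w$.

The indicator that $\Delta_\ell\not\equiv0\pmod q$ depends only on inputs that share a tree with $\ell$. Thus each indicator uses at most $wD$ inputs, and each input is used by at most $wD$ indicators. Lemma 1 gives $\operatorname{Var}_\rho(N)\le|J|(wD)^2/4$. By Chebyshev's inequality,
$$
\Pr{}_\rho\Big(N<\frac{|J|}w\Big)\le\frac{w^2(wD)^2}{4|J|}\le\frac{w(wD)^4}{2n}\le\frac{2^{15}\lambda^9}{n}.
$$
Finally, $|J|/w\ge n/(2(wD)^2)=n/(2^9\lambda^4)$. ∎

## A6 Proof of Proposition 1

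Take $p=k/n$, so that $\lambda=\max\{2\cdot8^d,\,2^dn/k\}$. It suffices to show that the overlap is at most $C\lambda^5/\sqrt n$. We may assume that $\lambda^5\le\sqrt n$.

Let $E$ be the set in Lemma 2. Apply (1) to the union of $E$ and all strings whose weight is not $k$:
$$
\operatorname{ov}(Y,U_k)\le U_k(E)+\Pr(Z_H\text{ is irregular},\,Y\notin E)+\max_{\rho\text{ regular}}\Pr{}_\rho(S=k).
$$
Here and below, a maximum over no assignments is zero.

The distribution $U_k$ is $B_p$ conditioned on weight $k$. That weight is a mode under $B_p$, so it has probability at least $1/(n+1)$. Since $\lambda^2\le n^{1/5}$,
$$
U_k(E)\le(n+1)\exp(-n^{4/5}/16)\le C/\sqrt n.
$$
The second term is at most $2^{12}\lambda^6/n$ by Lemma 2.

For the third term, use Lemma 3 with $q=0$, condition on the inputs outside $J$, and apply (F2):
$$
\Pr{}_\rho(S=k)\le\Big(\frac{2^9\lambda^4}{n}\Big)^{1/2}+\frac{2^{15}\lambda^9}{n}.
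$$
Since $\lambda^4\le\sqrt n$, all terms are at most $C\lambda^5/\sqrt n$. For $k=\lfloor n/2\rfloor$ we have $n/k\le3$, so $\lambda=2\cdot8^d$. ∎

## A7 Proof of Proposition 2

A *term* is a requirement that certain inputs take specified values. The following lemma and its proof are adapted from Lovett, Wu and Zhang (2021).

**Lemma A3.** *Consider a list of terms, each involving at most $d$ inputs. Let $p_T$ be the probability that $T$ is the first term in the list satisfied by $Z$. Then $\sum_Tp_T^{2/3}\le3^d$.*

*Proof.* Let $A_T$ be the set of points at which $T$ is the first satisfied term. Draw $\omega\in\{0,1,*\}^m$ with independent coordinates, using probabilities $1/4$, $1/4$ and $1/2$. Let $r_T$ be the probability that $\omega$ has a completion in $A_T$.

Two independent uniform completions of $\omega$ are distributed as the pair in (F3). The Cauchy–Schwarz inequality gives
$$
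p_T^2=\big(\mathrm E[\Pr(A_T\mid\omega)]\big)^2\le r_T\,\mathrm E\big[\Pr(A_T\mid\omega)^2\big]\le r_T\,p_T^{4/3}.
$$
Thus $p_T^{2/3}\le r_T$, and it remains to show that $\sum_Tr_T\le3^d$.

Suppose that $\omega$ has a completion $x\in A_T$. Let $G$ be the set of inputs of $T$ that are starred in $\omega$. Obtain $\omega'$ by assigning them as $T$ requires. Then $x$ also completes $\omega'$. Consequently, $T$ is the first term whose inputs are all assigned, and assigned correctly, in $\omega'$; an earlier such term would be satisfied by $x$.

Hence $\omega'$ determines $T$, and the pair $(\omega',G)$ determines $\omega$. Moreover, $\Pr(\omega)=2^{|G|}\Pr(\omega')$. For each $\omega'$, the sum of $2^{|G|}$ over subsets $G$ of the inputs of $T$ is at most $3^d$. Summing over $\omega'$ completes the proof. ∎

List the paths to leaves labeled one, starting with those of the first tree, then those of the second, and so on. Each path is a term on at most $d$ inputs. The first one in $Y$ is at position $i$ exactly when the first satisfied term belongs to tree $i$.

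Under $U_k$, there is always a first one, and it is at any given position with probability at most $k/n$. Grouping strings by this position can only increase the overlap. Therefore,
$$
\operatorname{ov}(Y,U_k)\le\sum_{i=1}^n\min\Big\{\sum_{T\text{ in tree }i}p_T,\ \frac kn\Big\}
\le\sum_T\min\Big\{p_T,\frac kn\Big\}
\le\Big(\frac kn\Big)^{1/3}\sum_Tp_T^{2/3}.
$$
Lemma A3 gives the result. ∎

## A8 Proofs of Proposition 3 and Corollaries 1 and 2

*Proposition 3.* Complementing the outputs lets us assume that $k\le n/2$. We have $2^d\le n^{0.01}$. If $n/k\le n^{0.08}$, Proposition 1 bounds the overlap by $Cn^{0.45-0.5}$. Otherwise, Proposition 2 bounds it by $n^{0.016-0.08/3}\le n^{-0.01}$. ∎

*Corollary 1.* For large $n$, Proposition 3 excludes overlap $1-\varepsilon$ at depth at most $(\log_2n)/100$. The upper bound is the result cited in Section 2. ∎

*Corollary 2.* Run the $n$ query algorithms on a uniformly random memory, answering zero after $d$ probes if an algorithm has not stopped. This is a forest of depth $d$. Each string in the slice is produced by at least one memory state, so it has probability at least $2^{-r}\binom n{\lfloor n/2\rfloor}^{-1}$. Since $r\ge0$, the overlap is at least $2^{-r}$. Now apply Proposition 1. ∎

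## A9 Proof of Proposition 4

Take $p=1/2$, so that $\lambda=2w^3\le2n^{0.03}$. We may assume that $n$ is large.

The support of $\nu$ contains a whole slice with weight within $q$ of $n/2$. It therefore has probability at least $c/\sqrt n$ under $B_{1/2}$. Lemma 2 gives
$$
\nu(E)\le C\sqrt n\exp(-n^{0.94}/64).
$$

Let $\rho$ be regular, and let $1\le b\le q-1$. Apply Lemma 3 with the modulus $q'=q/\gcd(b,q)$, which is odd and at least three. If $\Delta_\ell\not\equiv0\pmod{q'}$, then $b\Delta_\ell\not\equiv0\pmod q$, so
$$
|\cos(\pi b\Delta_\ell/q)|\le\cos(\pi/q)\le\exp(-1/q^2).
$$
Conditioning on the inputs outside $J$ yields
$$
\big|\mathrm E_\rho[e^{2\pi\mathrm ibS/q}]\big|
\le\mathrm E_\rho\Big[\prod_{\ell\in J}|\cos(\pi b\Delta_\ell/q)|\Big]
\le\frac{2^{15}\lambda^9}{n}+\exp\Big(-\frac n{2^9\lambda^4q^2}\Big)
\le Cn^{-0.73}.
$$
The last step uses $\lambda^4q^2\le16n^{0.79}$. By Fourier inversion,
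$$
\Pr{}_\rho(S\bmod q\in\Lambda)\le|\Lambda|/q+Cqn^{-0.73}.
$$
Apply (1) to the union of $E$ and the complement of the support of $\nu$. With Lemma 2,
$$
\operatorname{ov}(Y,\nu)\le\nu(E)+\frac{2^{12}\lambda^6}{n}+\frac{|\Lambda|}q+Cqn^{-0.73}\le\frac{|\Lambda|}q+Cn^{-1/3}. \qquad ∎
$$

## A10 Proof of Proposition 5

Take $p=1/2$ and $\lambda\le2n^{0.03}$ as before. All $o(1)$ terms below are uniform over forests and assignments.

Put $h=\sqrt n/4$. Let $\psi_0(y)$ equal $1$ if the weight of $y$ lies in $[n/2,n/2+h)$, equal $-1$ if it lies in $[n/2-h,n/2)$, and equal $0$ otherwise. Let $\psi=-1$ on $E$ and $\psi=\psi_0$ elsewhere. Then $-1\le\psi\le\psi_0\le1$.

Since $\nu\le2B_{1/2}$, Lemma 2 gives $\nu(E)=o(1)$. With $\Phi$ the standard normal distribution function, the central limit theorem for the binomial gives
$$
\mathrm E_\nu[\psi]=2\Phi(1/2)-1+o(1)\ge0.382-o(1).
$$

Now let $\rho$ be regular. Each regular output has variance $1/4$ and is uncorrelated with every other output. Hence $\sigma^2=\operatorname{Var}_\rho(S)\ge n/8$.

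Join two outputs if their trees share an input outside $H$. This is a dependency graph of degree at most $wD\le64n^{0.06}$. By (F4), the distribution function of $S$ is within $o(1)$ of a normal one with variance $\sigma^2$. The derivative of that normal density is bounded in absolute value by $1/(\sigma^2\sqrt{2\pi e})$. Comparing the two adjacent intervals of length $h$,
$$
\mathrm E_\rho[\psi(Y)]\le\mathrm E_\rho[\psi_0(Y)]\le\frac{h^2}{\sigma^2\sqrt{2\pi e}}+o(1)\le0.122+o(1).
$$

The irregular assignments contribute at most $\Pr(Z_H\text{ is irregular},\,Y\notin E)=o(1)$ to $\mathrm E[\psi(Y)]$. It follows that
$$
\mathrm E_\nu[\psi]-\mathrm E[\psi(Y)]\ge0.26-o(1).
$$
Since $\psi$ takes values in $[-1,1]$, the total variation distance is at least $0.13-o(1)$, which exceeds $1/8$ for large $n$. ∎
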